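\documentclass[a4paper,12pt,reqno]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{notat}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbb M}
\newcommand{\tM}{\widetilde{\mathbb M}}
\newcommand{\G}{\mathbb G}
\newcommand{\tG}{\widetilde{\mathbb G}}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\hD}{\widehat D}
\newcommand{\bphi}{\bar\varphi}
\newcommand{\sd}{\mathsf d}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title{\sc The Coarea Formula for Lipschitz Mappings of Carnot--Carath\'eodory Spaces}
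\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the coarea formula for every Lipschitz mapping from a measurable subset of a Carnot manifold into another Carnot manifold. Nothing is assumed about the depths of the spaces or the kernel of the differential. In particular, the formula holds for Lipschitz mappings between arbitrary Carnot groups. We also show that almost every level set has, at almost every point, a unique tangent measure, namely the Hausdorff measure on the kernel of the differential. The proof follows the level sets of a smoothed mapping as the smoothing scale tends to zero. Their mass changes at a rate which is quadratic in the deviation of the mapping from a homomorphism, and a square function estimate makes this rate integrable.
\end{abstract}

\tableofcontents

\section{Introduction}

The identity studied in this paper is
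\begin{equation}\label{main}
\int\limits_A u(x)\,\cJ(\hD\varphi(x))\,d\cH^{\nu}(x)
=\int\limits_{\tM}d\cH^{\tilde\nu}(y)\int\limits_{\varphi^{-1}(y)}u(x)\,d\cH^{\nu-\tilde\nu}(x).
\end{equation}
In it $\M$ and $\tM$ are Carnot manifolds (equiregular sub-Riemannian manifolds) of Hausdorff dimensions $\nu\ge\tilde\nu$, and $\varphi$ maps a set $A\subset\M$ into $\tM$. The coarea factor $\cJ$ depends only on the $hc$-differential $\hD\varphi$, which for Carnot groups is the Pansu differential.

In Euclidean spaces the formula holds for all Lipschitz mappings \cite[3.2.11]{F}. Whether the same is true for the Carnot--Carath\'eodory metrics has been a long-standing question, even for Carnot groups; see \cite{M1,JNV,C,AY}. The known results impose either additional smoothness on $\varphi$ or restrictions on the two spaces.

The first kind of result goes back to Pansu \cite{P} and Heinonen \cite{H}, who considered real-valued functions. Karmanova and Vodopyanov \cite{KV} proved \eqref{main} for contact mappings of arbitrary Carnot manifolds. They require classical smoothness $C^{M+1}$, where $M$ is the depth of $\M$, or $C^1$ if the characteristic set is negligible. Their argument starts from the Riemannian coarea formula. This is not available for a Lipschitz mapping, which may fail to be classically differentiable on a set of positive measure \cite{M2}.

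For Lipschitz mappings of Carnot groups, Magnani proved a coarea inequality \cite{M1}. He obtained the equality for real-valued functions \cite{M2} and for mappings $\mathbb H^n\to\R^k$ of a Heisenberg group with $k\le n$ \cite{M3}. Julia, Nicolussi Golo and Vittone \cite{JNV} treated continuously Pansu differentiable mappings for which the kernel of the differential has a complementary subgroup. Corni \cite{C} proved a reverse inequality under a lower Ahlfors bound on the level sets. The case $\nu=\tilde\nu$ belongs to the area formula, for which see \cite{K}.

Without a complementary subgroup, level sets can be very irregular. Kozhevnikov \cite{Ko} found nonsingular continuously Pansu differentiable mappings $\mathbb H^1\to\R^2$ with level curves of zero or infinite $\cH^2$-measure. For mappings $\mathbb H^n\to\R^{2n}$ the formula was first proved under a H\"older condition on the horizontal derivatives \cite{Ko,MST}. In 2026 Antonelli and Young \cite{AY} proved it for all Lipschitz mappings $\mathbb H^n\to\R^{2n}$. They record the case $\mathbb H^n\to\R^k$, $n<k<2n$, as open.

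Our aim is to remove all these restrictions. \emph{We prove \eqref{main} for arbitrary Carnot manifolds, every measurable set $A$, and every locally Lipschitz mapping $\varphi:A\to\tM$} (Theorem~\ref{coarea}). The basis vector fields need only be of class $C^{1,\alpha}$, and the measures may be Hausdorff or spherical. We also identify the tangent measures of almost every level set (Theorem~\ref{tangent}).

The method is as follows. We smooth $\varphi$ at scale $t$ and obtain mappings $F_t$ whose level sets are submanifolds. We measure these by a fixed differential form $\Omega$ of weight $\nu-\tilde\nu$. The form is not closed, so mass is created or lost as $t$ varies. Suppose that near a point $\varphi$ differs from a homomorphism by $\beta$ at scale $t$. Then the level set moves with speed $O(\beta)$. Nilpotent Lie algebras are unimodular, and this makes the kernel of a homomorphism a critical point of $\int\Omega$. Hence the mass changes at the rate $O(\beta^2)$. We prove that $\beta^2$ is integrable with respect to $dx\,dt/t$. So on almost every level set the total change is finite, and near almost every point it is negligible at small scales.

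Several ideas are borrowed. The principle that the defect of the coarea formula is controlled by a sum of squared $\beta$-numbers is due to Antonelli and Young \cite{AY}, who apply it to the symplectic area of level curves. The scalar estimate in Lemma~\ref{scalar} is a form of Dorronsoro's theorem \cite{D}, which is known on Heisenberg groups \cite{FO} and Carnot groups \cite{R}. Related estimates with noncommutative targets are due to Li \cite{L1,L2}. Smoothing by a center of mass, followed by pulling back forms, is the technique of Kleiner, M\"uller and Xie \cite{KMX}.

Section~2 contains the local geometry and a density lemma. Section~3 proves the square function estimate, and Section~4 studies level sets at regular points. Section~5 disposes of the degenerate points, and Section~6 assembles the formula.

For the spherical measures of the quasimetric $d_2$ used in \cite{KV}, the factor is explicit (Corollary~\ref{explicit}). For instance, for $\varphi:\mathbb H^n\to\R^k$ and every $1\le k\le 2n$,
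$$
\cJ(\hD\varphi)=\frac{\omega_{2n}}{\omega_k\,\omega_{2n-k}}\sqrt{\det(D_H\varphi\,D_H\varphi^*)},
$$
where $\omega_j$ is the volume of the unit ball of $\R^j$ and $D_H\varphi$ is the matrix of horizontal derivatives. Contact $C^1$-mappings are locally Lipschitz. Thus the theorem of \cite{KV} is a particular case of ours, up to the normalization of the measures.

\section{Preliminaries}

\begin{defn}[as in \cite{KV}]
A connected smooth Riemannian manifold $\M$ of dimension $N$, with subbundles $H_1\subsetneq\dots\subsetneq H_M=T\M$, is a \emph{Carnot manifold} if near each point there are a frame $X_1,\dots,X_N$ of class $C^{1,\alpha}$, $0<\alpha\le1$, and degrees $w_1\le\dots\le w_N$ such that

(1) $H_k$ is spanned by the $X_i$ with $w_i\le k$;

(2) $[X_i,X_j]=\sum_{w_k\le w_i+w_j}c_{ijk}X_k$;

(3) the bracket maps $H_1\otimes(H_k/H_{k-1})$ onto $H_{k+1}/H_k$ for $1\le k<M$.
\end{defn}

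\begin{notat}
Let $n_k=\dim H_k/H_{k-1}$, $n=n_1$ and $\nu=\sum w_i$. The Carnot--Carath\'eodory distance $d_{cc}$ is the infimum of the lengths of curves tangent to $H_1$, and $B(x,r)$ is its open ball. The Euclidean ball of radius $R$ about $0$ is $B_R$. The coframe dual to $\{X_i\}$ is $\{\vartheta_i\}$, and $dx=\vartheta_1\wedge\dots\wedge\vartheta_N$. Put
$$
\delta_t\xi=(t^{w_i}\xi_i)_i,\qquad
\theta_x(\xi)=\exp\Bigl(\sum\xi_iX_i\Bigr)(x),\qquad
\theta_{x,t}=\theta_x\circ\delta_t .
$$
The same objects for $\tM$ carry a tilde, its volume is $dy$, and $\alpha$ is common to both spaces. We assume that $\kappa:=\nu-\tilde\nu\ge0$.

All arguments are local, and frames are fixed. In estimates, $x$ ranges over a compact set and the variables $\xi,\eta,\zeta$ over a bounded set. Constants may depend on these sets, and $t$ is small in terms of them.
\end{notat}

We use two facts about Carnot manifolds.

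\begin{thm}[\cite{KV0}]\label{bb}
{\rm(1)} The brackets $[e_i,e_j]=\sum_{w_k=w_i+w_j}c_{ijk}(x)e_k$ make $\R^N$ a stratified Lie algebra.

{\rm(2)} Locally, $d_{cc}(x,\theta_x\xi)$ is comparable to $\max_i|\xi_i|^{1/w_i}$.
\end{thm}

With the Baker--Campbell--Hausdorff product $\xi\cdot\eta$, this algebra is a Carnot group $\G_x$, the \emph{tangent cone} at $x$. The inverse of $\xi$ is $-\xi$, and Lebesgue measure is a Haar measure. Let $\widehat X^x_i$ be the left-invariant fields equal to $e_i$ at $0$. Put
$$
X_i^{x,t}=\theta_{x,t}^*(t^{w_i}X_i),\qquad
\ell_{x,t}(\xi,\eta)=\theta_{\theta_{x,t}\xi,\,t}^{-1}(\theta_{x,t}\eta).
$$
Note that $\theta_x^{-1}z=-\theta_z^{-1}x$, so $\ell_{x,t}$ is antisymmetric. The next lemma is a version of the local approximation theorem (cf.\ \cite{KV0}).

\begin{lem}\label{charts}
{\rm(a)} $X_i^{x,t}=\widehat X_i^x+O(t^\alpha)$. Hence $\theta_{x,t}^*dx=t^\nu j_{x,t}(\xi)\,d\xi$ with $j_{x,t}=1+O(t^\alpha)$, and $B(x,r)$ has volume comparable to $r^\nu$.

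{\rm(b)} $\ell_{x,t}(\xi,\eta)=(-\xi)\cdot\eta+O(t^\alpha)$ in the $C^1$-norm.

{\rm(c)} We have
\begin{equation}\label{holder}
C^{-1}|\xi-\eta|\le t^{-1}d_{cc}(\theta_{x,t}\xi,\theta_{x,t}\eta)\le C|\xi-\eta|^{1/M}.
\end{equation}
As $t\to0$, the middle term converges uniformly to the Carnot--Carath\'eodory distance of $\G_x$.
\end{lem}

\begin{proof}
(a) Write $\partial_{\xi_j}[\theta_{x,t}(s\xi)]=\sum_kT_{kj}(s)\,t^{w_k}X_k$. The variational equation reads $T'=\mathrm{Id}-\mathcal A(s)T$, $T(0)=0$, where
$$
\mathcal A_{kj}(s)=\sum_i\xi_i\,t^{w_i+w_j-w_k}c_{ijk}(\theta_{x,t}(s\xi)).
$$
The matrix $\mathcal A$ differs from $\operatorname{ad}\xi$ by $O(t^\alpha)$. With $\operatorname{ad}\xi$ in place of $\mathcal A$, the matrix $T(1)$ is the unipotent matrix of the left-invariant coframe of $\G_x$. Inverting $T(1)$ gives (a).

(b) By (a) and Gronwall's inequality, the flow of $\sum\zeta_iX_i^{x,t}$ takes $\xi$ in unit time to $\xi\cdot\zeta+O(t^\alpha)$. This gives the uniform estimate, since $\ell_{x,t}$ is bounded by Theorem~\ref{bb}. For $x'=\theta_{x,t}\xi$, the mapping $\ell_{x,t}(\xi,\cdot)$ carries $X_i^{x,t}$ to $X_i^{x',t}$, and $\widehat X_i^{x'}=\widehat X_i^x+O(t^\alpha)$. This gives the derivative in $\eta$. Antisymmetry gives the derivative in $\xi$.

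(c) By (b), $|\ell_{x,t}(\xi,\eta)|$ is comparable to $|\xi-\eta|$, and \eqref{holder} follows from Theorem~\ref{bb}. Take horizontal curves for $\{X_i^{x,t}\}$ and for $\{\widehat X_i^x\}$ with the same origin and the same bounded controls. Their lengths agree up to $o(1)$, and their endpoints up to $O(t^\alpha)$. In either metric this gap costs $O(t^{\alpha/M})$, which proves the convergence.
\end{proof}

\begin{defn}\label{meas}
A continuous symmetric function $\sd$, defined near the diagonal and locally comparable to $d_{cc}$, is an \emph{admissible distance} if $t^{-1}\sd(\theta_{x,t}\xi,\theta_{x,t}\eta)$ converges as $t\to0$, locally uniformly in $(x,\xi,\eta)$. The limit is denoted by $\sd_x(\xi,\eta)$.

Let $\cF_r(\sd)$ be either the family of closed sets of $\sd$-diameter at most $r$, or the family of closed $\sd$-balls of radius $r$. Put
$$
\cH^s(S)=\lim_{\delta\to0}\inf\Bigl\{\sum r_i^s:\ S\subset\bigcup S_i,\ S_i\in\cF_{r_i}(\sd),\ r_i\le\delta\Bigr\}.
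$$
The two choices give the Hausdorff and the spherical measure. We fix an admissible distance and one of the choices on each of $\M$ and $\tM$. The corresponding measure of $\sd_x$ on $\G_x$ is $\cH^s_x$.
\end{defn}

By Lemma~\ref{charts}, $\sd_x$ is homogeneous and left-invariant. The admissible distances include $d_{cc}$, every homogeneous distance on a Carnot group, and the quasimetric
$$
d_2(x,\theta_x\xi)=\max_k\Bigl(\sum_{w_i=k}\xi_i^2\Bigr)^{1/(2k)}.
$$

\begin{defn}
Let $x$ be a density point of the domain $A$ of $\varphi$, and let $q=\varphi(x)$. A graded homomorphism $L:\G_x\to\tG_q$ is the \emph{$hc$-differential} $\hD\varphi(x)$ if
$$
\tilde d_{cc}(\varphi(z),\tilde\theta_qL\theta_x^{-1}z)=o(d_{cc}(x,z))\quad\text{as }A\ni z\to x .
$$
If $L$ is not surjective, its \emph{coarea factor} $\cJ(L)$ is zero. Otherwise it is the constant for which
\begin{equation}\label{factor}
\int_{\tG_q}\cH_x^\kappa(S\cap L^{-1}(b))\,d\cH^{\tilde\nu}_q(b)=\cJ(L)\,\cH_x^\nu(S)
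\end{equation}
for all Borel sets $S$. The left-hand side is a Haar measure, so this constant exists (cf.\ \cite{M1}).
\end{defn}

The following lemma is a form of Federer's density theorems; see \cite[2.10.17--18]{F} and \cite{M4}.

\begin{lem}\label{density}
Let $\mu$ be a Radon measure, $S_0$ a Borel set, and $s\ge0$. Suppose that for each $x\in S_0$
$$
r^{-s}(\theta_{x,r}^{-1})_\#\mu\to\lambda_x\quad\text{weakly as }r\to0,
$$
where $\lambda_x$ is a Haar measure of a graded subgroup of $\G_x$ and depends continuously on $x$. Then the function
$$
\Theta(x)=\sup\{\lambda_x(S):\ 0\in S\in\cF_1(\sd_x)\}
$$
is positive and continuous, $\mu\res S_0=\Theta\,\cH^s\res S_0$, and $\lambda_x=\Theta(x)\,\cH^s_x\res\operatorname{supp}\lambda_x$.
\end{lem}

\begin{proof}
\step{I} Let $\sd_j\to\sd_x$ locally uniformly and $\lambda_j\to\lambda_x$ weakly. Assume that the members of $\cF_1(\sd_j)$ containing $0$ are uniformly bounded. Then $\sup\{\lambda_j(S):0\in S\in\cF_1(\sd_j)\}\to\Theta(x)$. Indeed, a Hausdorff limit of such sets lies in a member of $\cF_1(\sd_x)$, which gives the upper bound. Conversely, let $0\in S\in\cF_1(\sd_x)$ and $\tau<1$. For large $j$, a fixed neighborhood of $\delta_\tau S$ lies in a member of $\cF_1(\sd_j)$, and $\lambda_x(\delta_\tau S)=\tau^s\lambda_x(S)$. This gives the lower bound. Hence $\Theta$ is continuous, and
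$$
\lim_{r\to0}r^{-s}\sup\{\mu(S):\ x\in S\in\cF_r(\sd)\}=\Theta(x).
$$

\step{II} Let $S'\subset S_0$ be a relatively compact Borel set. Suppose $\Theta<c$ on $S'$. Let $S'_j$ consist of those $x\in S'$ for which $\mu(S)\le cr^s$ whenever $x\in S\in\cF_r$ and $r<1/j$. Then $\mu^*(S'_j)\le c\,\cH^s(S')$ and $S'_j\uparrow S'$. So $\mu(S')\le c\,\cH^s(S')$.

\step{III} Suppose $\Theta>c$ on $S'$, and let $O\supset S'$ be open of finite measure. The sets $S\in\cF_r$ with $S\subset O$, $r\le\delta$ and $\mu(S)>cr^s$ cover $S'$ finely. Choose disjoint $S_i\in\cF_{r_i}$ among them so that each such $S\in\cF_r$ meets some $S_i$ with $r_i\ge r/2$. Then $\sum r_i^s\le\mu(O)/c$. For every $k$, the set $S'\setminus\bigcup_{i\le k}S_i$ is covered by members of $\cF_{Cr_i}$, $i>k$. Letting $k\to\infty$ and then $\delta\to0$ gives $c\,\cH^s(S')\le\mu(O)$. So $c\,\cH^s(S')\le\mu(S')$.

Splitting $S_0$ into pieces on which $\Theta$ is almost constant, we get the first identity. The second is the first one applied to $\lambda_x$ on $\G_x$.
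\end{proof}

In particular, $dx=\Theta_{\M}\,\cH^\nu$ and $dy=\Theta_{\tM}\,\cH^{\tilde\nu}$ with positive continuous densities. The same densities relate Lebesgue and Hausdorff measure on the tangent cones.

\section{Approximation by Graded Mappings}

\begin{assump}\label{AK}
Let $\varphi:A\to\tM$ be Lipschitz and let $K\subset A$ be compact. We suppose that $K\subset U'\Subset U$ and $\varphi(K)\subset\widetilde U$, where the open sets $U$ and $\widetilde U$ are relatively compact in the domains of the frames and are so small that the following hold.

(1) There are iterated brackets of $e_1,\dots,e_n$, the $k$th of length $w_k$, that form a basis of $\G_x$ for every $x\in\overline U$.

(2) There is a smooth mapping $\pi$ into $\R^{\tilde n}$ such that the matrix $\Pi(p)$ with columns $\widetilde X_1\pi(p),\dots,\widetilde X_{\tilde n}\pi(p)$ is invertible on the closure of $\widetilde U$.
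\end{assump}

Put $\rho(x)=d_{cc}(x,K)$. For $x\notin K$ take the first point of a fixed dense sequence in $K$ that lies within $2\rho(x)$ of $x$, and let $\bphi(x)$ be the value of $\varphi$ there. On $K$ put $\bphi=\varphi$. Then $\bphi$ is Borel, and
\begin{equation}\label{coarse}
\tilde d_{cc}(\bphi(x),\bphi(x'))\le C\bigl(d_{cc}(x,x')+\rho(x)+\rho(x')\bigr).
\end{equation}
Throughout, we write
$$
q=\bphi(x),\qquad g_{x,t}=\tilde\theta_{q,t}^{-1}\circ\bphi\circ\theta_{x,t}.
$$
When $\rho(x)/t$ is bounded, $g_{x,t}$ is bounded on bounded sets, and by \eqref{holder}
\begin{equation}\label{gmod}
|g_{x,t}(\xi)-g_{x,t}(\eta)|\le C\bigl(|\xi-\eta|^{1/M}+\rho(\theta_{x,t}\xi)/t\bigr).
\end{equation}

\begin{defn}
A family of measurable functions $f_\iota(x,t)$ is \emph{square summable} if for every $R$ there is $t_R>0$ such that
$$
\sup_\iota\int_0^{t_R}\int_{\{\rho<Rt\}}|f_\iota(x,t)|^2\,dx\,\frac{dt}t<\infty .
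$$
We write $f\approx f'$ if $f-f'$ is square summable. Any parameters in such a relation range over bounded sets, and the bound is uniform in them.
\end{defn}

We have $t^\varepsilon\approx0$ for $\varepsilon>0$. Also $\rho/t\approx0$, because $\int_{\rho/R}^\infty(\rho/t)^2\,dt/t=R^2/2$ for $\rho>0$. Square summability is preserved by finite sums and by integration over a parameter. It is also preserved by the substitution $x\mapsto e^{stX_i}x$ with $i\le n$ and $s$ bounded, since this flow has bounded Jacobian and changes $\rho$ by $O(t)$.

Fix an even function $\Phi\in C_c^\infty(B_1)$ with $\Phi\ge0$ and $\int\Phi=1$.

\begin{lem}\label{scalar}
Let $h$ be a Lipschitz function on $\M$, and put $\Delta_i(x,t)=t^{-1}(h(e^{tX_i}x)-h(x))$. Then for $i,j\le n$ and bounded $s$,
\begin{equation}\label{second}
t^{-1}\bigl(h(e^{stX_i}x)-h(x)\bigr)\approx s\Delta_i(x,t),\qquad
\Delta_i(e^{stX_j}x,t)\approx\Delta_i(x,t).
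\end{equation}
\end{lem}

\begin{proof}
\step{I} Let $\psi_x$ range over a bounded subset of $C_c^\infty(B_R)$, measurably in $x$. Assume that $\int\psi_x=0$ and $\int\xi_i\psi_x=0$ for $i\le n$. We claim that
\begin{equation}\label{LP}
\int_0^{t_0}\int_{U'}\Bigl|\frac1t\int\psi_x(\xi)\,h(\theta_{x,t}\xi)\,d\xi\Bigr|^2dx\,\frac{dt}t\le C
\end{equation}
for small $t_0$, where $C$ does not depend on the choice of $\psi_x$ within this subset.

Having zero mean, $\psi_x$ is the divergence of a compactly supported vector field. Expand this field in the divergence-free frame $\widehat X_j^x$, and write each $\widehat X_j^x$ through products of horizontal fields. This gives $\psi_x=\sum_{i\le n}\widehat X_i^x\psi_{x,i}$, where the $\psi_{x,i}$ again form a bounded family of test functions. Moreover, $\int\psi_{x,i}=-\int\xi_i\psi_x=0$.

Let $Q_t^i:L^2(U)\to L^2(U')$ have the kernel $k_t^i(x,z)=t^{-\nu}\psi_{x,i}(\theta_{x,t}^{-1}z)$. By Lemma~\ref{charts}(a) and integration by parts, the expression inside the modulus in \eqref{LP} equals
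$$
\sum_i\int X_ik_t^i(x,\cdot)\,(h-h(x))\,dz+O(t^\alpha)=-\sum_iQ_t^i(X_ih)(x)+O(t^\alpha).
$$
Here $X_ih\in L^\infty$. Drop the index $i$. The kernel $k_t$ is $O(t^{-\nu})$ and vanishes for $d_{cc}(x,z)>Ct$. It is $Ct^{-\nu-1}$-Lipschitz in $z$, and $\int k_t(x,z)\,dz=O(t^\alpha)$. So for $s\le t$ the kernel $\int k_t(x,z)k_s(x',z)\,dz$ of $Q_tQ_s^*$ is $O(t^{-\nu}(s/t+s^\alpha))$ and vanishes for $d_{cc}(x,x')>Ct$. Schur's test gives $\|Q_tQ_s^*\|\le C(s/t)^\alpha$. Expanding the square, we obtain
$$
\Bigl\|\int_0^{t_0}Q_t^*f_t\,\frac{dt}t\Bigr\|_2^2\le C\int_0^{t_0}\|f_t\|_2^2\,\frac{dt}t .
$$
By duality $\int_0^{t_0}\|Q_tf\|_2^2\,dt/t\le C\|f\|_2^2$, and \eqref{LP} follows.

\step{II} Put $h_t(x)=\int\Phi(\xi)h(\theta_{x,t}\xi)\,d\xi$. By Step~I, $t^{-1}(h_t-h_{t/2})$ lies in $L^2(U'\times(0,t_0),dx\,dt/t)$. Summing over the scales $2^{-j}t$, with weights $2^{-j}$, we see that $t^{-1}(h_t-h)$ lies there too.

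In each relation of \eqref{second}, the difference of the two sides has the form $t^{-1}\sum_mc_mh(x_m)$. Each $x_m$ is obtained from $x$ by at most two horizontal flows, so $h$ may be replaced by $h_t$. Further, $x_m=\theta_{x,t}(\zeta_m+O(t^\alpha))$, where $\sum c_m=0$ and $\sum c_m\zeta_m$ has zero horizontal part. By Lemma~\ref{charts},
$$
h_t(x_m)=\int\Phi((-\zeta_m)\cdot\xi)\,h(\theta_{x,t}\xi)\,d\xi+O(t^{1+\alpha/M}).
$$
The function $\psi_x(\xi)=\sum c_m\Phi((-\zeta_m)\cdot\xi)$ satisfies the conditions of Step~I, and the lemma follows.
\end{proof}

Now let $h:\M\to\R^{\tilde n}$ be a Lipschitz extension of $\pi\circ\varphi|_K$. Then $|h-\pi\circ\bphi|\le C\rho$. Define bounded vectors in the first layer of $\tG_q$ by
$$
a_i(x,t)=\Pi(q)^{-1}\Delta_i(x,t),\qquad i\le n .
$$
Lemma~\ref{scalar} and \eqref{coarse} give
\begin{equation}\label{slow}
a_i(e^{stX_j}x,t)\approx a_i(x,t).
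\end{equation}

\begin{lem}\label{onestep}
For $i\le n$ and bounded $s$ we have $g_{x,t}(se_i)\approx s\,a_i(x,t)$.
\end{lem}

\begin{proof}
Let $s>0$; the other case is the same. For $\tau\in[0,s]$ put $\gamma(\tau)=e^{\tau tX_i}x$ and $r(\tau)=\rho(\gamma(\tau))/t$. The function $r$ is $C_0$-Lipschitz for some constant $C_0>0$.

\step{I} Take a maximal set $\mathcal T\subset[0,s]$ containing $0$ whose distinct points satisfy $|\tau-\tau'|\ge(r(\tau)+r(\tau'))/(2C_0)$. By maximality, each $\tau\in[0,s]$ is within $2r(\tau)/C_0$ of $\mathcal T$. By \eqref{coarse}, $\bphi\circ\gamma$ is $Ct$-Lipschitz on $\mathcal T$. Extend it to the closure, fill the gaps with almost shortest horizontal curves, and keep it constant after the last point. We get a $Ct$-Lipschitz curve $c$ with
$$
c(0)=q,\qquad\tilde d_{cc}(c(\tau),\bphi(\gamma(\tau)))\le Ct\,r(\tau).
$$
It is horizontal, so $\dot c=t\sum_{j\le\tilde n}u_j\widetilde X_j(c)$ with $|u|\le C$.

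\step{II} Put $v(\tau)=\int_0^\tau u-\tau a_i$. Since $t^{-1}(\pi\circ c)'=\Pi(q)u+O(t)$, we have
$$
|v(\tau)|\le v^*(\tau):=C\Bigl(\Bigl|\frac{h(\gamma(\tau))-h(x)}t-\tau\Delta_i\Bigr|+r(\tau)+r(0)+t\Bigr),
$$
and $v^*(\tau)\approx0$ by Lemma~\ref{scalar}. Let $Y_j$ be the left-invariant fields of $\tG_q$. The curve $z=\tilde\theta_{q,t}^{-1}\circ c$ solves $\dot z=\sum u_jY_j(z)+O(t^\alpha)$. The curve $\tau a_i$ solves the same equation with the constant control $a_i$ and no error. Subtract, and integrate by parts the term containing $u-a_i=\dot v$:
\begin{multline*}
z(\tau)-\tau a_i=\sum_j\Bigl[v_j(\tau)Y_j(z(\tau))-\int_0^\tau v_j\,\frac{d}{d\sigma}Y_j(z)\,d\sigma\\
+\int_0^\tau (a_i)_j\bigl(Y_j(z)-Y_j(\sigma a_i)\bigr)d\sigma\Bigr]+O(t^\alpha).
\end{multline*}
Gronwall's inequality gives $|z(s)-sa_i|\le C(v^*(s)+\int_0^sv^*+t^\alpha)$. Finally, $|g_{x,t}(se_i)-z(s)|\le Cr(s)$. All these bounds are square summable.
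\end{proof}

For a linear mapping $\Lambda:\G_x\to\tG_q$ put
$$
P_\Lambda(\xi,\eta)=\Lambda(\xi\cdot\eta)-\Lambda\xi\cdot\Lambda\eta .
$$
This is a polynomial of bounded degree, and $\|P_\Lambda\|$ denotes a fixed norm on such polynomials. Its bilinear part is $\frac12(\Lambda[\xi,\eta]-[\Lambda\xi,\Lambda\eta])$.

\begin{thm}\label{beta}
There is a bounded Borel family of graded linear mappings $\Lambda=\Lambda_{x,t}:\G_x\to\tG_q$ such that for every $R$ the function
$$
\beta_R(x,t)=t^\alpha+\|g_{x,t}-\Lambda\|_{L^1(B_R)}+\|P_\Lambda\|
$$
is square summable. For almost every $x\in K$, $\Lambda_{x,t}$ has a limit as $t\to0$.
\end{thm}

\begin{proof}
\step{I} For a word $\mathbf s=((i_1,s_1),\dots,(i_m,s_m))$ with $i_j\le n$, put
$$
\mathbf s(e)=(s_1e_{i_1})\cdots(s_me_{i_m})\in\G_x,\qquad
\mathbf s(a)=(s_1a_{i_1})\cdots(s_ma_{i_m})\in\tG_q,
$$
where $a_i=a_i(x,t)$. We claim that, for bounded $m$ and $s_j$,
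\begin{equation}\label{word}
g_{x,t}(\mathbf s(e))\approx\mathbf s(a).
\end{equation}
Let $x_0=x$, $x_j=e^{s_jtX_{i_j}}x_{j-1}$ and $z_j=\tilde\theta_{q,t}^{-1}\bphi(x_j)$. Lemma~\ref{charts}(b), Lemma~\ref{onestep} and \eqref{slow} give
$$
(-z_{j-1})\cdot z_j\approx\tilde\ell_{q,t}(z_{j-1},z_j)=g_{x_{j-1},t}(s_je_{i_j})\approx s_ja_{i_j}(x_{j-1},t)\approx s_ja_{i_j}(x,t).
$$
Hence $z_m\approx\mathbf s(a)$. Also $\theta_{x,t}^{-1}x_m=\mathbf s(e)+O(t^\alpha)$. So by \eqref{gmod}, $g_{x,t}(\mathbf s(e))$ differs from $z_m$ by at most $C(t^{\alpha/M}+\rho(x_m)/t)$. This proves \eqref{word}.

\step{II} Let $\mathbb F$ be the free nilpotent group of step $\max(M,\widetilde M)$ with generators $\epsilon_1,\dots,\epsilon_n$, identified with its Lie algebra. Let $\epsilon_{(1)},\dots,\epsilon_{(N)}$ be the brackets of Assumption~\ref{AK}(1), formed from these generators. Denote by $T_x\xi$ the image of $\sum\xi_k\epsilon_{(k)}$ under the homomorphism $\epsilon_i\mapsto e_i\in\G_x$. The linear mappings $T_x$ and $T_x^{-1}$ are bounded. Define $\Lambda$ by letting $\Lambda T_x\xi$ be the image of the same element under $\epsilon_i\mapsto a_i\in\tG_q$. Then $\Lambda$ is linear, graded and bounded.

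Every element of a bounded subset of $\mathbb F$ is a product of boundedly many factors $s\epsilon_i$ with $s$ bounded \cite[Lemma 1.40]{FS}. Choose such a word for $\sum\xi_k\epsilon_{(k)}$; it does not depend on $(x,t)$. Apply \eqref{word} to this word, and to the concatenation of two such words:
$$
g_{x,t}(T_x\xi)\approx\Lambda T_x\xi,\qquad
g_{x,t}(T_x\xi\cdot T_x\eta)\approx\Lambda T_x\xi\cdot\Lambda T_x\eta .
$$
Integrate over $\xi,\eta$ and change variables. For every $R$ we get
$$
\int_{B_R}|g_{x,t}-\Lambda|\approx0,\qquad
\int_{B_R}\int_{B_R}|g_{x,t}(\xi\cdot\eta)-\Lambda\xi\cdot\Lambda\eta|\,d\xi\,d\eta\approx0 .
$$
Left translations preserve Lebesgue measure, so these imply $\int_{B_1}\int_{B_1}|P_\Lambda|\approx0$. By the equivalence of norms, $\|P_\Lambda\|\approx0$.

Finally, $h$ is Lipschitz along the integral curves of $X_i$. Hence $\Delta_i(x,t)$, and with it $\Lambda_{x,t}$, converges for almost every $x$.
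\end{proof}

The differentiability theorem of Vodopyanov \cite{V} is a by-product, and we record it in the form we need.

\begin{cor}\label{rad}
At almost every $x\in K$ the mapping $\varphi$ is $hc$-differentiable, and $g_{x,t}\to\hD\varphi(x)$ locally uniformly. The differential is measurable in $x$.
\end{cor}

\begin{proof}
Take a density point $x$ of $K$ at which $L=\lim\Lambda_{x,t}$ exists and $\int_0\beta_R^2\,dt/t<\infty$ for all $R$. For small $t$ there is $t'\in[t,2t]$ with $\beta_R(x,t')=o(1)$. Hence $P_L=0$. Since $g_{x,t}=\delta_{t'/t}\circ g_{x,t'}\circ\delta_{t/t'}$ and $L$ is graded, $g_{x,t}\to L$ in $L^1_{loc}$. At a density point $\rho(z)=o(d_{cc}(x,z))$, so by \eqref{gmod} the convergence is locally uniform. It remains to use \eqref{holder} in $\tM$ and the bound $\tilde d_{cc}(\varphi(z),\bphi(z))\le C\rho(z)$ for $z\in A$.
\end{proof}

\section{Properties of Level Sets}

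\begin{assump}\label{AE}
In this section $E\subset K$ is a compact set with the following properties.

(1) The differential $L_x=\hD\varphi(x)$ exists and is continuous on $E$.

(2) For every $R$, $g_{x,t}\to L_x$ in $L^1(B_R)$ uniformly on $E$.

(3) For some set $I$ of $\widetilde N$ indices, the minor of $L_x$ with columns in $I$ is nonzero and has constant sign on $E$. Its modulus is denoted by $J_0(x)$.
\end{assump}

Since $L_x$ is graded, $I$ contains $\tilde n_k$ indices of degree $k$. Hence $\sum_{i\notin I}w_i=\kappa$. Put
$$
\Omega=\pm\bigwedge_{i\notin I}\vartheta_i,\qquad\widetilde\Omega=\tilde\vartheta_1\wedge\dots\wedge\tilde\vartheta_{\widetilde N}.
$$
Let $\Omega_0$ and $\widetilde\Omega_0$ be the corresponding left-invariant forms on the tangent cones. We choose the sign so that $\Omega_0\wedge L_x^*\widetilde\Omega_0=J_0(x)\,d\xi$. Let $\lambda_x$ be the Haar measure induced by $\Omega_0$ on $\ker L_x$; it is continuous in $x\in E$. Finally, put
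$$
\rho_E=d_{cc}(\cdot,E),\qquad\mathcal R=\{(x,t):\ \rho_E(x)<3t,\ 0<t<t_0\},
$$
where $t_0$ is small.

For a $C^1$-mapping $F:\mathcal R\to\tM$ write $F_t=F(\cdot,t)$. Let $D(x,t)$ be the matrix of $dF_t(x)$ in the frames $\{t^{w_i}X_i\}$ and $\{t^{\tilde w_j}\widetilde X_j\}$. Let $V(x,t)$ be the coordinate vector of $t\partial_tF$ in the second frame.

\begin{prop}\label{smooth}
There are a $C^1$-mapping $F:\mathcal R\to\tM$ and a radius $R$ such that, with $\beta=\beta_R$,

{\rm(a)} $\tilde d_{cc}(F_t(x),\bphi(x))\le Ct$;

{\rm(b)} $|D-\Lambda|+|V|\le C\beta$;

{\rm(c)} as $t\to0$, $\tilde\theta_{\varphi(x),t}^{-1}\circ F_t\circ\theta_{x,t}-L_x\to0$ in $C^1(\theta_{x,t}^{-1}B(x,3t))$ uniformly in $x\in E$, and $\sup|V(\cdot,t)|\to0$.
\end{prop}

\begin{proof}
We shall take for $F(x,t)$ the center of mass, that is, the point $p$ near $\bphi(x)$ for which
\begin{equation}\label{com}
\int\Phi(\theta_{x,t}^{-1}z)\,\tilde\theta_p^{-1}(\bphi(z))\,dz=0 .
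\end{equation}

\step{I} Fix $(x,t)\in\mathcal R$. Choose $R_0$, independent of $(x,t)$, with $\theta_{x,t}(B_{R_0})\supset B(x,3t)$. Let $\zeta\in B_{R_0}$ and $s\in(\frac12,2)$. For the pair $(\theta_{x,t}\zeta,st)$ and the point $p=\tilde\theta_{q,t}(a)$, equation \eqref{com} becomes
$$
\Psi(a,\zeta,s):=s^{-\nu}\int\Phi(\delta_{1/s}\ell_{x,t}(\zeta,\xi))\,\tilde\ell_{q,t}(a,g_{x,t}(\xi))\,j_{x,t}(\xi)\,d\xi=0 .
$$
Only $\xi$ in a fixed ball $B_R$ contribute. For a measurable $g:B_R\to\tG_q$ bounded by a fixed constant, put
$$
\Psi_g(a,\zeta,s)=\int\Phi(\eta)\,\bigl[(-a)\cdot g(\zeta\cdot\delta_s\eta)\bigr]\,d\eta .
$$
Changing variables to $\xi=\zeta\cdot\delta_s\eta$ shows that $\Psi_g$ is smooth, with derivatives bounded independently of $g$. By Lemma~\ref{charts}, for $a$ in any fixed ball,
\begin{equation}\label{psi}
\|\Psi-\Psi_g\|_{C^1}\le C\bigl(t^\alpha+\|g_{x,t}-g\|_{L^1(B_R)}\bigr).
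\end{equation}
The $k$th layer of $\Psi_g$ is minus the $k$th layer of $a$ plus a polynomial in the lower layers of $a$. So $a\mapsto\Psi_g$ is a polynomial diffeomorphism, and both it and its inverse have bounded coefficients. Denote its zero by $\mathcal M_g(\zeta,s)$.

Apply \eqref{psi} with $g=g_{x,t}$. For small $t$, the equation $\Psi=0$ has exactly one solution $a=\mathcal M(\zeta,s)$ in any sufficiently large fixed ball. This solution is bounded independently of the ball, it is $C^1$, and $(\partial_a\Psi)^{-1}$ is bounded there. Compare the equations for $\mathcal M$ and $\mathcal M_g$, and then the formulas for their implicit derivatives. By \eqref{psi},
\begin{equation}\label{MM}
\|\mathcal M-\mathcal M_g\|_{C^1}\le C\bigl(t^\alpha+\|g_{x,t}-g\|_{L^1(B_R)}\bigr).
\end{equation}
Put $F(x,t)=\tilde\theta_{q,t}\mathcal M(0,1)$. Then (a) holds. By uniqueness, $F(\theta_{x,t}\zeta,st)=\tilde\theta_{q,t}\mathcal M(\zeta,s)$ wherever the left-hand side is defined. Thus $F\in C^1$.

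\step{II} Let $g=\Lambda$ be linear. We have
$$
\Lambda(\zeta\cdot\delta_s\eta)=\Lambda\zeta\cdot\Lambda\delta_s\eta+P_\Lambda(\zeta,\delta_s\eta),\qquad P_\Lambda(0,\cdot)=0,
$$
and $\int\Phi(\eta)\Lambda\delta_s\eta\,d\eta=0$ because $\Phi$ is even. Hence $\Psi_\Lambda(\Lambda\zeta,\zeta,s)=O(\|P_\Lambda\|\,|\zeta|)$, and so
$$
|\mathcal M_\Lambda(\zeta,s)-\Lambda\zeta|\le C\|P_\Lambda\|\,|\zeta| .
$$
Take $\Lambda=\Lambda_{x,t}$ in \eqref{MM}. At $(\zeta,s)=(0,1)$ we find that $\mathcal M$, $\partial_s\mathcal M$ and $\partial_\zeta\mathcal M-\Lambda$ are all $O(\beta)$. By Lemma~\ref{charts}(a), the rescaled frames differ from the coordinate frames by $O(\beta)$ at the points $0$ and $\mathcal M(0,1)$. This proves (b).

For $x\in E$ take $g=L_x$. Then $\mathcal M_g(\zeta,s)=L_x\zeta$, and (c) follows from \eqref{MM} and Assumption~\ref{AE}(2).
\end{proof}

Define $J(x,t)$ by $\Omega\wedge F_t^*\widetilde\Omega=J\,dx$. Up to the fixed sign, $J$ is the minor of $D$ with columns in $I$. A homomorphism has a constant matrix in left-invariant frames. So (c) shows that $D(x',t)-L_x\to0$ uniformly for $x\in E$ and $x'\in B(x,3t)$. After decreasing $t_0$ we therefore have $|D|\le C$ and $C^{-1}\le J\le C$ on $\mathcal R$, and $\int_{\mathcal R}\beta^2\,dx\,dt/t<\infty$.

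Thus $F_t$ is a submersion. Let $\sigma_y^t$ be the positive measure induced by $\Omega$ on the submanifold $F_t^{-1}(y)$. By Fubini's theorem,
\begin{equation}\label{fub}
\int f\,J\,dx=\int\sigma_y^t(f)\,dy .
\end{equation}
If $f$ is continuous on $\mathcal R$ and vanishes for $\rho_E>2t$, then $\sigma_y^t(f)$ is continuous in $(y,t)$, by the implicit function theorem.

Choose a $C^1$-function $\chi(x,t)$ with values in $[0,1]$ such that
$$
\chi=1\ \text{ if }\rho_E\le t,\qquad\chi=0\ \text{ if }\rho_E\ge2t,\qquad|t\partial_t\chi|+|t^{w_i}X_i\chi|\le C .
$$
To construct it, take a smooth $\chi_1$ equal to $1$ on $[0,\frac54]$ and to $0$ on $[\frac74,\infty)$. Average $\chi_1(\rho_E(z)/t)$ with the weight $\Phi(\theta_{x,ct}^{-1}z)\,dz$ for a small constant $c$. The bounds follow from Lemma~\ref{charts}(b). Put
$$
\mu_y^t=\chi(\cdot,t)\,\sigma_y^t .
$$
The next lemma is the main step of the proof.

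\begin{lem}\label{balance}
There are a continuous vector field $W=\sum W_i(x,t)\,t^{w_i}X_i$ with $|W_i|\le C|V|$ and a continuous function $\Gamma$ on $\mathcal R$, vanishing for $\rho_E>2t$, such that
\begin{equation}\label{bal}
\mu_y^{t_2}(\psi)-\mu_y^{t_1}(\psi)=\int_{t_1}^{t_2}\bigl(\mu_y^t(W\psi)+\sigma_y^t(\Gamma\psi)\bigr)\frac{dt}t
\end{equation}
for all $y$, all $\psi\in C^1(U)$ and $0<t_1<t_2<t_0$. Moreover,
\begin{equation}\label{finite}
\int_{\mathcal R}|\Gamma|\,dx\,\frac{dt}t<\infty .
\end{equation}
\end{lem}

\begin{proof}
\step{I} Consider the $(\widetilde N-1)$-form $\Xi_t=\widetilde\Omega(t\partial_tF,dF_t\,\cdot,\dots,dF_t\,\cdot)$, and let $f\in C_c^\infty(\widetilde U)$. For smooth $F$, Cartan's formula gives $t\partial_tF_t^*(f\widetilde\Omega)=d(f(F_t)\Xi_t)$. Integrating by parts, we get
$$
t\frac d{dt}\int\psi\chi f(F_t)J\,dx=\int f(F_t)\bigl(\psi\,t\partial_t\chi\,J\,dx\pm d(\psi\chi\Omega)\wedge\Xi_t\bigr),
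$$
with a sign depending only on the dimensions. Once integrated in $t$, this identity involves only first derivatives of $F$. By approximation it holds for $F\in C^1$. Define $W$, $b$ and $\Gamma$ by
$$
\pm d\psi\wedge\Omega\wedge\Xi_t=(W\psi)J\,dx,\qquad\pm d\Omega\wedge\Xi_t=bJ\,dx,\qquad\Gamma=t\partial_t\chi+W\chi+b\chi .
$$
By \eqref{fub}, the identity says that \eqref{bal} holds after integration against $f(y)\,dy$. Both sides of \eqref{bal} are continuous in $y$, so it holds for every $y$.

\step{II} Use the coframe $\{t^{-w_i}\vartheta_i\}$ to identify forms at $x$ with forms on the Lie algebra of $\G_x$. Then
\begin{gather*}
dx=t^\nu d\xi,\qquad\Omega=t^\kappa\Omega_0,\qquad\Xi_t=t^{\tilde\nu}D^*(\iota_V\widetilde\Omega_0),\\
d\Omega=t^\kappa(d_0\Omega_0+O(t)).
\end{gather*}
Here $d_0$ is the exterior differential on left-invariant forms of $\G_x$. The last equality holds because the rescaled frame has the structure functions $t^{w_i+w_j-w_k}c_{ijk}$. Since $\kappa+\tilde\nu=\nu$, the powers of $t$ cancel, and $|W_i|\le C|V|$.

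Put $\Upsilon=\iota_V\widetilde\Omega_0$. Proposition~\ref{smooth}(b) gives $|\Upsilon|\le C\beta$ and
$$
|b|\le C|d_0\Omega_0\wedge\Lambda^*\Upsilon|+C\beta^2 .
$$
A nilpotent Lie algebra is unimodular, so its forms of degree one less than the dimension are closed. This applies to $\Omega_0\wedge\Lambda^*\Upsilon$ on $\G_x$ and to $\Upsilon$ on $\tG_q$. Hence
$$
d_0\Omega_0\wedge\Lambda^*\Upsilon=\pm\,\Omega_0\wedge d_0\Lambda^*\Upsilon=\pm\,\Omega_0\wedge(d_0\Lambda^*-\Lambda^*\tilde d_0)\Upsilon .
$$
On $1$-forms, the operator $d_0\Lambda^*-\Lambda^*\tilde d_0$ is dual, up to sign, to $\Lambda[\cdot,\cdot]-[\Lambda\cdot,\Lambda\cdot]$. So it is $O(\|P_\Lambda\|)$ there, and by the Leibniz rule in all degrees. We conclude that $|b|\le C\beta^2$, and
$$
|\Gamma|\le C\beta^2+C\,\mathbf 1_{\{t\le\rho_E\le2t\}} .
$$
The first term is integrable by Theorem~\ref{beta}. The indicator has $dt/t$-integral at most $\log2$ for each $x$. This proves \eqref{finite}.
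\end{proof}

Let $\mathcal E_y$ be the measure $|\Gamma|\,d\sigma_y^t\,dt/t$ on $\mathcal R$. By \eqref{fub} and \eqref{finite}, the function
$$
G(y)=\mu_y^{t_0/2}(U)+\mathcal E_y(\mathcal R)
$$
is integrable. In particular, it is finite almost everywhere.

\begin{lem}\label{limit}
If $G(y)<\infty$, then $\mu_y^t$ converges weakly, as $t\to0$, to a finite measure $\mu_y$ supported in $E\cap\varphi^{-1}(y)$. For every Borel function $\psi\ge0$,
\begin{equation}\label{disint}
\int\mu_y(\psi)\,dy=\int_E\psi\,J_0\,dx .
\end{equation}
\end{lem}

\begin{proof}
Taking $\psi=1$ in \eqref{bal} gives $\mu_y^t(U)\le G(y)$ for all $t$. For $\psi\in C^1$ we have $|W\psi|\le Ct$. So the integral in \eqref{bal} converges at $t=0$, and the limit exists. The claim about the support follows from Proposition~\ref{smooth}(a) and \eqref{coarse}.

For continuous $\psi$, \eqref{fub} gives $\int\mu_y^t(\psi)\,dy=\int\psi\chi J\,dx$. As $t\to0$, we have $\chi\to\mathbf 1_E$, and $J\to J_0$ on $E$. Dominated convergence on both sides yields \eqref{disint}. It extends to Borel functions by the monotone class theorem.
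\end{proof}

\begin{thm}\label{blowup}
Let $G(y)<\infty$. Then at every $x\in E\cap\varphi^{-1}(y)$ outside a set that is null for both $\mu_y$ and $\cH^\kappa$,
\begin{equation}\label{blow}
r^{-\kappa}(\theta_{x,r}^{-1})_\#\mu_y\to\lambda_x\quad\text{weakly as }r\to0 .
\end{equation}
\end{thm}

\begin{proof}
\step{I} Put $e(x,r)=\mathcal E_y(B(x,r)\times(0,r))$. We claim that outside such a null set
\begin{equation}\label{good}
e(x,r)=o\bigl(r^\kappa+\mu_y(B(x,5r))\bigr).
\end{equation}
Let $S_\varepsilon$ consist of the points at which $e(x,r)>\varepsilon(r^\kappa+\mu_y(B(x,5r)))$ for arbitrarily small $r$. The $5r$-covering lemma gives disjoint balls $B(x_i,r_i)$ satisfying this inequality, with $r_i<\delta$ and $S_\varepsilon\subset\bigcup B(x_i,5r_i)$. Then
$$
\sum_i\bigl(r_i^\kappa+\mu_y(B(x_i,5r_i))\bigr)\le\varepsilon^{-1}\mathcal E_y(\{t<\delta\}).
$$
The right-hand side tends to $0$ with $\delta$, because $\mathcal E_y$ is finite. So $S_\varepsilon$ is null for both measures.

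\step{II} Fix $x\in E\cap\varphi^{-1}(y)$ satisfying \eqref{good}. Put $\mu_y^0=\mu_y$ and
$$
m(r)=\sup_{0\le t\le r}\mu_y^t(B(x,r)).
$$
Let $\psi\in C_c^\infty(\R^N)$ be supported so near $0$ that $\psi_r=\psi\circ\theta_{x,r}^{-1}$ is supported in $B(x,r)$ for small $r$. For $t\le r$ we have $|t^{w_i}X_i\psi_r|\le Ct/r$. By Proposition~\ref{smooth}(c), $|W\psi_r|\le o(1)\,t/r$ as $r\to0$. Therefore \eqref{bal} and \eqref{good} give, uniformly in $0\le t\le r$,
\begin{equation}\label{comp}
|\mu_y^t(\psi_r)-\mu_y^r(\psi_r)|\le o(1)\,m(r)+Ce(x,r)=o\bigl(r^\kappa+m(5r)\bigr).
\end{equation}
On $B(x,r)$ we have $\chi(\cdot,r)=1$. In the chart $\theta_{x,r}$, the set $F_r^{-1}(y)$ is the zero set of a mapping that tends to the submersion $L_x$ in $C^1$. Also $r^{-\kappa}\theta_{x,r}^*\Omega\to\Omega_0$ by Lemma~\ref{charts}(a). Hence
\begin{equation}\label{top}
r^{-\kappa}\mu_y^r(\psi_r)\to\lambda_x(\psi).
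\end{equation}

\step{III} Take $\psi\ge0$ equal to $1$ near $0$. Then $\psi_r=1$ on $B(x,cr)$ for some $0<c<1$. By \eqref{comp} and \eqref{top},
$$
m(cr)\le Cr^\kappa+o(1)\,m(5r).
$$
So $\bar m(r)=r^{-\kappa}m(r)$ satisfies $\bar m(cr/5)\le C+\frac12\bar m(r)$ for all $r$ below some $r_1$. It is bounded on $[cr_1/5,r_1]$, since $m\le G(y)$. By iteration it is bounded on $(0,r_1]$.

The right-hand side of \eqref{comp} is therefore $o(r^\kappa)$. Taking $t=0$ and using \eqref{top}, we get $r^{-\kappa}\mu_y(\psi_r)\to\lambda_x(\psi)$ for every $\psi$ supported near $0$. A dilation removes the restriction on the support.
\end{proof}

\begin{thm}[Local coarea formula]\label{local}
There is a positive continuous function $\Theta$ on $E$ such that
\begin{equation}\label{muy}
\mu_y=\Theta\,\cH^\kappa\res(E\cap\varphi^{-1}(y))\quad\text{for almost every }y .
\end{equation}
Formula \eqref{main} holds for every Borel function $u\ge0$ that vanishes off $E$.
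\end{thm}

\begin{proof}
Let $\Theta$ be the function associated with $\lambda_x$ in Lemma~\ref{density}. That lemma and Theorem~\ref{blowup} give \eqref{muy}. By \eqref{disint}, the right-hand side of \eqref{main} equals
$$
\int\mu_y\Bigl(\frac u\Theta\Bigr)\frac{dy}{\Theta_{\tM}(y)}
=\int_Eu(x)\,\frac{J_0(x)\,\Theta_{\M}(x)}{\Theta(x)\,\Theta_{\tM}(\varphi(x))}\,d\cH^\nu(x).
$$
It remains to identify the fraction. The fibers of $L_x$ are cosets of $\ker L_x$. By Lemma~\ref{density} and left invariance, $\Omega_0$ induces on each of them the measure $\Theta(x)\cH_x^\kappa$. Fubini's theorem for $\Omega_0\wedge L_x^*\widetilde\Omega_0=J_0(x)\,d\xi$ now shows that the fraction is the constant in \eqref{factor}.
\end{proof}

\section{The Degeneration Set}

Let $\varphi:A\to\tM$ be locally Lipschitz on a measurable set $A$. By Corollary~\ref{rad}, it is $hc$-differentiable almost everywhere. Let $Z$ be the set where $\hD\varphi$ exists and is not surjective. The next result is known for Carnot groups \cite{M1}; the proof is the usual covering argument.

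\begin{thm}\label{degen}
If $S\subset A$ is the union of $Z$ and an $\cH^\nu$-null set, then $\cH^\kappa(S\cap\varphi^{-1}(y))=0$ for almost every $y$. Moreover, for almost every $y$ the measure $\cH^\kappa\res\varphi^{-1}(y)$ is finite in a neighborhood of each point of $A$.
\end{thm}

\begin{proof}
We work in a small open set $O$, and $|\cdot|$ denotes volume. Let $S\subset A\cap O$. Suppose that at each $x\in S$ the closure $Y(x,r)$ of $\varphi(A\cap B(x,r))$ satisfies $|Y(x,r)|\le\varepsilon r^{\tilde\nu}$ for all small $r$. Cover $S$ by balls $B(x_i,5r_i)$ satisfying this bound, where $r_i<\delta$ and the balls $B(x_i,r_i)\subset O$ are disjoint. The $C\delta$-approximation to $\cH^\kappa(S\cap\varphi^{-1}(y))$ is at most
$$
C\sum_ir_i^\kappa\,\mathbf 1_{Y(x_i,5r_i)}(y).
$$
The integral of this function is at most $C\varepsilon\sum r_i^\nu\le C\varepsilon|O|$. Let $\delta\to0$. Fatou's lemma gives
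$$
\int^*\cH^\kappa(S\cap\varphi^{-1}(y))\,dy\le C\varepsilon|O| .
$$
Since $\varphi$ is Lipschitz, the hypothesis always holds with some fixed $\varepsilon$. This proves local finiteness. It also settles null sets, for which $|O|$ can be taken arbitrarily small.

If $x\in Z$, then $\tilde\theta_{\varphi(x),r}^{-1}Y(x,r)$ lies in an $o(1)$-neighborhood of a bounded part of the proper subspace $\operatorname{im}\hD\varphi(x)$. So on $Z$ the hypothesis holds for every $\varepsilon>0$.
\end{proof}

\section{The Coarea Formula}

\begin{thm}[Coarea Formula]\label{coarea}
Let $\M$ and $\tM$ be Carnot manifolds of Hausdorff dimensions $\nu\ge\tilde\nu$, with the measures of Definition~{\rm\ref{meas}}. Let $A\subset\M$ be measurable, and let $\varphi:A\to\tM$ be locally Lipschitz for the Carnot--Carath\'eodory metrics. Then for every measurable $u:A\to[0,\infty]$,
$$
\int\limits_Au(x)\,\cJ(\hD\varphi(x))\,d\cH^{\nu}(x)
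=\int\limits_{\tM}d\cH^{\tilde\nu}(y)\int\limits_{\varphi^{-1}(y)}u(x)\,d\cH^{\nu-\tilde\nu}(x).
$$
The inner integral is defined for almost every $y$ and is measurable in $y$.
\end{thm}

\begin{proof}
Up to a null set, $A$ is a countable union of compact sets $K$ satisfying Assumption~\ref{AK}. Apply Corollary~\ref{rad} and the theorems of Lusin and Egorov. They show that $A\setminus Z$ is, up to a null set, a countable disjoint union of compact sets $E_j$ satisfying Assumption~\ref{AE}. Egorov's theorem is needed only along $t=2^{-k}$, since the other scales are obtained by dilation.

By Theorem~\ref{degen}, the set $A\setminus\bigcup E_j$ contributes to neither side. By the same theorem, changing $u$ on a null set affects neither side, so we may take $u$ Borel. Now apply Theorem~\ref{local} to each $u\mathbf 1_{E_j}$ and sum over $j$.
\end{proof}

\begin{thm}\label{tangent}
Under the same hypotheses, for almost every $y\in\tM$ and $\cH^\kappa$-almost every $x\in\varphi^{-1}(y)$, the differential $\hD\varphi(x)$ exists and is surjective, and
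$$
r^{-\kappa}(\theta_{x,r}^{-1})_\#\bigl(\cH^\kappa\res\varphi^{-1}(y)\bigr)\to\cH_x^\kappa\res\ker\hD\varphi(x)\quad\text{weakly as }r\to0 .
$$
\end{thm}

\begin{proof}
For almost every $y$, the sets $E_j$ cover $\cH^\kappa$-almost all of $\varphi^{-1}(y)$. Fix $E=E_j$. By \eqref{blow}, \eqref{muy} and the continuity of $\Theta$, the rescalings of $\cH^\kappa\res(E\cap\varphi^{-1}(y))$ converge at almost every point to $\lambda_x/\Theta(x)$. By Lemma~\ref{density} this is the stated limit. The measure $\cH^\kappa\res(\varphi^{-1}(y)\setminus E)$ is finite near $E$. Hence its $\kappa$-density is zero at $\cH^\kappa$-almost every point of $E$ \cite[2.10.19(4)]{F}.
\end{proof}

\begin{cor}\label{explicit}
For the spherical measures of $d_2$ and $\tilde d_2$, Theorem~{\rm\ref{coarea}} holds with
$$
\cJ(L)=\sqrt{\det(LL^*)}\,\prod_{k=1}^M\frac{\omega_{n_k}}{\omega_{\tilde n_k}\,\omega_{n_k-\tilde n_k}}
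$$
for surjective $L$. Here $\omega_0=1$, and $\tilde n_k=0$ for $k>\widetilde M$.
\end{cor}

\begin{proof}
The unit $d_2$-ball of $\G_x$ is a product of Euclidean unit balls, one in each layer. The kernel of $L$ is a graded ideal. So left translation by $\xi$ maps it onto the affine subspace $\xi+\ker L$, and the map is unipotent and preserves Lebesgue measure. The section of the ball by this subspace is a product of sections of Euclidean balls, and is largest for $\xi=0$. By Lemma~\ref{density}, Lebesgue measure on $\ker L$ equals $\prod\omega_{n_k-\tilde n_k}\cdot\cH_x^\kappa$. Likewise $\Theta_{\M}=\prod\omega_{n_k}$ and $\Theta_{\tM}=\prod\omega_{\tilde n_k}$. It remains to apply the Euclidean coarea formula to the linear mapping $L$.
\end{proof}

\begin{rem}
In \cite{KV} the covering balls are required to have their centers on the covered set. On almost every level set this does not change the measure. Indeed, the null sets are the same, and the supremum defining $\Theta$ is attained at the centered ball. So Step~III of Lemma~\ref{density} can be carried out with centered balls.
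\end{rem}

\begin{thebibliography}{99}

\bibitem{AY} G.~Antonelli, R.~Young, \emph{Area of H\"older curves and coarea formula on the Heisenberg group}, arXiv:2605.15987.

\bibitem{C} F.~Corni, \emph{A reverse coarea-type inequality in Carnot groups}, Ann. Inst. Fourier 72 (2022), 155--185.

\bibitem{D} J.~R.~Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.

\bibitem{FO} K.~F\"assler, T.~Orponen, \emph{Dorronsoro's theorem in Heisenberg groups}, arXiv:1901.04767.

\bibitem{F} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FS} G.~B.~Folland, E.~M.~Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton Univ. Press, 1982.

\bibitem{H} J.~Heinonen, \emph{Calculus on Carnot groups}, Fall School in Analysis (Jyv\"askyl\"a, 1994), Univ. Jyv\"askyl\"a, 1995.

\bibitem{JNV} A.~Julia, S.~Nicolussi Golo, D.~Vittone, \emph{Area of intrinsic graphs and coarea formula in Carnot groups}, arXiv:2004.02520.

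\bibitem{K} M.~Karmanova, \emph{The area formula for Lipschitz mappings of Carnot--Carath\'eodory spaces}, arXiv:1110.5483.

\bibitem{KV0} M.~Karmanova, S.~Vodopyanov, \emph{Geometry of Carnot--Carath\'eodory spaces, differentiability, coarea and area formulas}, in: Analysis and Mathematical Physics, Birkh\"auser, 2009, 233--335.

\bibitem{KV} M.~Karmanova, S.~Vodopyanov, \emph{A coarea formula for smooth contact mappings of Carnot--Carath\'eodory spaces}, arXiv:1106.4391.

\bibitem{KMX} B.~Kleiner, S.~M\"uller, X.~Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

\bibitem{Ko} A.~Kozhevnikov, \emph{Propri\'et\'es m\'etriques des ensembles de niveau des applications diff\'erentiables sur les groupes de Carnot}, thesis, Universit\'e Paris-Sud, 2015.

\bibitem{L1} S.~Li, \emph{Coarse differentiation and quantitative nonembeddability for Carnot groups}, arXiv:1304.6633.

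\bibitem{L2} S.~Li, \emph{Stratified $\beta$-numbers and traveling salesman in Carnot groups}, arXiv:1902.03268.

\bibitem{M1} V.~Magnani, \emph{On a general coarea inequality and applications}, Ann. Acad. Sci. Fenn. Math. 27 (2002), 121--140.

\bibitem{M2} V.~Magnani, \emph{The coarea formula for real-valued Lipschitz maps on stratified groups}, Math. Nachr. 278 (2005), 1689--1705.

\bibitem{M3} V.~Magnani, \emph{Area implies coarea}, Indiana Univ. Math. J. 60 (2011), 77--100.

\bibitem{M4} V.~Magnani, \emph{On a measure-theoretic area formula}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 885--891.

\bibitem{MST} V.~Magnani, E.~Stepanov, D.~Trevisan, \emph{A rough calculus approach to level sets in the Heisenberg group}, J. London Math. Soc. 97 (2018), 495--522.

\bibitem{P} P.~Pansu, \emph{G\'eom\'etrie du groupe d'Heisenberg}, thesis, Universit\'e Paris VII, 1982.

\bibitem{R} S.-Y.~Ryoo, \emph{Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces}, arXiv:2207.11305.

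\bibitem{V} S.~K.~Vodopyanov, \emph{Geometry of Carnot--Carath\'eodory spaces and differentiability of mappings}, Contemp. Math. 424 (2007), 247--301.

\end{thebibliography}

\end{document}
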